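# Non-abelian paracanonical base locus, Shafarevich morphism, and canonical systems of étale covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caucci showed that the paracanonical base locus of a smooth projective variety $X$ is the relative base locus of $\omega_X$ over the Albanese variety. We prove a non-abelian version. Line bundles are replaced by flat bundles with finite monodromy, and the Albanese morphism by any morphism to a compact space with a large local system. In particular, a variety with a large local system has a finite étale cover with globally generated canonical bundle, and hence with indecomposable derived category. If the algebraic monodromy group is semisimple, the canonical bundle of a suitable cover is very ample.

## 1. Introduction

This note is about the base points of the canonical system of a smooth projective variety $X$, and about which of them can be removed by a flat twist. One reason to ask comes from derived categories. Set
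$$\mathrm{PBs}|\omega_X|=\bigcap_{P\in \mathrm{Pic}^0X}\mathrm{Bs}|\omega_X\otimes P|.$$

**Theorem 1.1** (Kawatani–Okawa [KO], Lin [Li]). *The category $\mathbf D^b(X)$ is semi-orthogonally indecomposable whenever $\mathrm{Bs}|\omega_X|$, or just $\mathrm{PBs}|\omega_X|$, is finite.*

See [Ok, Pi] for later criteria. For a holomorphic map $f\colon X\to S$ to a compact complex space, let $\mathfrak b(f)\subseteq\mathcal O_X$ be the relative base ideal, so that $\mathfrak b(f)\,\omega_X$ is the image of $f^*f_*\omega_X\to\omega_X$.

**Theorem 1.2** (Caucci [Ca]). *$\mathrm{PBs}|\omega_X|$ is the zero set of $\mathfrak b(a_X)$, where $a_X$ is the Albanese morphism.*

This rests on the Chen–Jiang decomposition [CJ, PPS], and it only sees the abelianization of $\pi_1(X)$. We extend it to linear representations of any rank.

If $\nu\colon X'\to X$ is a finite étale Galois cover, then $\mathfrak b(f\nu)$ descends to an ideal of $\mathcal O_X$. These ideals grow with the cover, so there is a largest one, which we call $\mathfrak p(f)$. It contains $\mathfrak b(f)$. When $S$ is a point we write $\mathfrak p_X$, and call it the *non-abelian paracanonical base ideal*. Decomposing $\nu_*\mathcal O_{X'}$ gives
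$$\mathfrak p_X\,\omega_X=\mathrm{Im}\Big[\bigoplus_V H^0(X,\omega_X\otimes V)\otimes V^\vee\to\omega_X\Big],$$
where $V$ runs over the flat bundles with finite monodromy.

A complex local system on $S$ is *large* if its pullback by every non-constant map from a compact Riemann surface has infinite monodromy. Our main result is

**Theorem 1.3.** *Let $X$ be a smooth projective variety, and $f\colon X\to S$ a holomorphic map to a compact complex space carrying a large local system. Then $\mathfrak p_X=\mathfrak p(f)$. Equivalently, on every sufficiently high finite étale cover $X'$ of $X$, the base scheme of $|\omega_{X'}|$ is the relative base scheme of $\omega_{X'}$ over $S$.*

**Corollary 1.4.** *Assume that $\pi_1(X)$ is linear. Then $\mathfrak p_X$ pulls back to the base ideal of the canonical bundle of the universal cover. If $\pi_1(X)$ is also torsion-free, then $\mathfrak p_X=\mathfrak b(\mathrm{sh}_X)$, where $\mathrm{sh}_X$ is the Shafarevich morphism.*

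For $\pi_1(X)$ free abelian, this gives back Theorem 1.2. Taking $f=\mathrm{id}$ in Theorem 1.3, or combining it with Theorem 1.1, we get

**Corollary 1.5.** *If $X$ carries a large local system, then some finite étale cover $X'$ has globally generated canonical bundle, and $\mathbf D^b(X')$ is indecomposable. A cover with indecomposable derived category exists as soon as $\mathfrak b(f)$ defines a finite set, for some $f$ as in Theorem 1.3.*

Our second result is the main new ingredient. For a representation $\rho$ of $\pi_1(X)$, let $X_\rho\to X$ be the Galois cover with group $\mathrm{Im}\,\rho$.

**Theorem 1.6.** *Let $\rho$ be a linear representation whose image has semisimple Zariski closure. Every holomorphic form of top degree on $X_\rho$ is a locally uniform limit of square-integrable ones. It is also a locally uniform limit of forms pulled back from finite intermediate covers.*

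Call $\rho$ *generically large* if it has infinite image on the normalization of every curve through a very general point.

**Corollary 1.7.** *(i) If $X$ has a generically large linear representation, then some finite étale cover has $p_g>0$.*

*(ii) If $X$ has a large representation with semisimple Zariski closure, then some finite étale cover has very ample canonical bundle.*

The closest earlier results known to us are the following.

- Corollary 1.5 for finite $a_X$ follows from [CJ].
- Yeung [Ye] proved Corollary 1.7(ii) for compact quotients of bounded symmetric domains.
- Yoo and Yum [YY] obtain canonical immersions of finite covers, assuming that an infinite cover has enough $L^2$ forms. Theorem 1.6 produces such forms.
- Under the hypothesis of Corollary 1.7(i), Deng and Wang [DW] proved $\chi(\omega_X)\geq0$. They obtain an $L^2$ form when the inequality is strict.
- Di Cerbo and Di Cerbo [DD] make Seshadri constants large on covers. This gives global generation of the canonical bundle twisted by an ample line bundle.

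Finally, we need Theorem 1.2 in families. We write $[m]$ for multiplication by $m$.

**Theorem 1.8.** *Let $p\colon\mathcal A\to B$ be an abelian scheme over a normal projective variety, and $a\colon X\to\mathcal A$ a morphism with $pa$ surjective. Then $[m]^*a_*\omega_X$ is $p$-relatively globally generated for some $m\geq1$.*

When $B$ is a point this is known [PPS, LPS], and it implies Theorem 1.2.

Our results are not effective and, unlike [Ca], they do not cover Kähler manifolds. We also do not know whether Theorem 1.3 holds for every $S$ with large algebraic fundamental group; see Remark 3.5.

**Notations.** We work over $\mathbb C$, and "linear" means linear over $\mathbb C$. We put $n=\dim X$ and fix a Kähler form $\kappa$ on $X$. Pullbacks to covers often keep their names. We write psh for plurisubharmonic.

## 2. Prerequisites

### 2.1. Base ideals and large spaces

For $\nu\colon X'\to X$ finite étale and any $\pi\colon S\to T$, the definitions give
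$$\mathfrak p(f\nu)=\mathfrak p(f)\,\mathcal O_{X'},\qquad \mathfrak p_X\subseteq\mathfrak p(\pi f)\subseteq\mathfrak p(f).\tag{2.1}$$
The last inclusion is an equality if $\pi$ is finite.

We call $S$ *large* if, for every non-constant map $C\to S$ from a compact Riemann surface, $\pi_1(C)$ has infinite image in the profinite completion of $\pi_1(S)$. Finitely generated linear groups are residually finite, so a space with a large local system is large. Products of large spaces are large, and so are spaces finite over a large one. The covers $[m]$ show that an abelian scheme over a large base is large.

### 2.2. Representations and covers

A finitely generated linear group has a *neat* subgroup of finite index [Ra, Theorem 6.11]. Every subgroup of a neat group has connected Zariski closure.

Let $G$ be a simple adjoint group, with its split $\mathbb Q$-structure. Zariski dense representations of a finitely generated group in $G$ form a Zariski open set defined over $\mathbb Q$ [AB, Proposition 8.2].

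Let $M$ be the corresponding subset of the character variety $M_B(X,G)$. Its complement is the union of the images of $M_B(X,H)$ for finitely many proper reductive subgroups $H$. So $M$ is absolutely constructible in Simpson's sense, and Eyssidieux's theorem on such sets ([Ey], recalled in [EKPR]) gives

**Theorem 2.1.** *Let $\Gamma_G$ be the quotient of $\pi_1(X)$ by the common kernel of all Zariski dense representations in $G$. The Galois cover with group $\Gamma_G$ is holomorphically convex. The quotient of its Remmert reduction by $\Gamma_G$ is projective.*

The group $\Gamma_G$ is the image of the sum $\rho_G$ of finitely many Zariski dense representations, namely a generic one in each irreducible component.

The next theorem goes back to ideas of Kazhdan and Lück.

**Theorem 2.2** ([YY]). *Let $\widetilde X\to X$ be Galois with group $\Gamma$. Let $\Gamma_j$ be a decreasing sequence of normal subgroups of finite index with trivial intersection. Then the Bergman kernels $K_j$ of holomorphic $n$-forms on $\widetilde X/\Gamma_j$ converge locally uniformly to the $L^2$ Bergman kernel $K$ of $\widetilde X$.*

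### 2.3. Harmonic maps

Let $\mathbb K$ be $\mathbb C$ or a finite extension of some $\mathbb Q_\ell$. Let $\mathcal N$ be the space of Hermitian, respectively ultrametric, norms on $\mathbb K^N$ that induce the standard norm on $\bigwedge^N\mathbb K^N$. Two norms have a common orthogonal basis $(e_j)$, and the formula $d^2=\sum_j\log^2(|e_j|/|e_j|')$ makes $\mathcal N$ a CAT(0) space.

Let $\widetilde X\to X$ be Galois with group $\Gamma$, and let $\tau\colon\Gamma\to\mathrm{SL}_N(\mathbb K)$ be irreducible. There is an equivariant, energy-minimizing, Lipschitz pluriharmonic map $u\colon\widetilde X\to\mathcal N$ [Co, GS]. We write $|\cdot|_x=u(x)$. Continuous convex functions pull back by $u$ to psh functions. This applies to $d(\cdot,o)$ for $o\in\mathcal N$, and to $\log|v|$ for $v\neq0$.

*The complex case* [Si]. The map $u$ is real analytic. The flat connection is $\nabla+\theta+\theta^*$, where $\nabla$ is unitary, $\theta$ is holomorphic for $\nabla^{0,1}$ and traceless, and $\theta\wedge\theta=0$. Let $\|\tau\|$ be the largest norm of the image of an element of a fixed finite symmetric generating set. Then
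$$\mathrm{Lip}(u)\leq C\log(2+\|\tau\|),\tag{2.2}$$
with $C$ independent of $\tau$. Indeed, geodesic interpolation over a triangulation gives an equivariant map satisfying such a bound. This bounds the energy of $u$, and the Bochner inequality bounds $\sup|du|^2$ by a multiple of the energy.

*The non-archimedean case* [GS, Ey]. On an open set of full measure we have, locally,
$$\Big|\sum c_je_j\Big|_x=\max_j|c_j|\,e^{h_j(x)}\tag{2.3}$$
for some basis $(e_j)$ and pluriharmonic functions $h_j$. There is a generically finite surjection $Y\to X$, with $Y$ smooth projective, on which the $\partial h_j$ become, up to order, global holomorphic forms $\alpha_1,\dots,\alpha_N$. On $Y\times_X\widetilde X$, for every $o\in\mathcal N$,
$$i\partial\bar\partial\,d(u,o)^2\geq\beta:=\sum_j i\alpha_j\wedge\bar\alpha_j.\tag{2.4}$$

### 2.4. Direct images and generic vanishing

We use the following facts about a morphism $g\colon X\to Z$ of projective varieties.

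(a) Suppose that $g$ is surjective, and that $L\equiv g^*A+\Delta$ is a line bundle, with $A$ an ample $\mathbb Q$-divisor and $(X,\Delta)$ klt. Then $H^1(Z,g_*(\omega_X\otimes L))=0$ [Ko2, Theorem 10.19].

(b) $Rg_*\omega_X$ is the sum of its shifted cohomology sheaves [Ko1].

(c) Suppose that $g$ is surjective and $Z$ is normal. If $U\subseteq Z$ is an analytic open set and $P$ is unitary flat on $g^{-1}(U)$, then the sheaves $R^jg_*(\omega_X\otimes P)$ are torsion-free on $U$ [Ta].

(d) If $Z$ is an abelian variety, then $\{P\in\mathrm{Pic}^0Z : H^k(R^jg_*\omega_X\otimes P)\neq0\}$ is a finite union of torsion translates of abelian subvarieties of codimension $\geq k$. This is due to Green–Lazarsfeld, Simpson and Hacon; see [PPS].

## 3. Proof of Theorem 1.3

We grant Theorems 1.6 and 1.8, which are proved in §5 and §6. The plan is to treat the semisimple part of the monodromy first, and then to climb through abelian schemes. It is suggested by the structure theorem for linear Shafarevich varieties in [CCE].

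### 3.1. Generically finite maps

The first lemma is a relative form of the main theorem of [DD].

**Lemma 3.1.** *Let $h\colon Y\to S$ be a map from a smooth projective variety to a large space. Let $s\in S$ satisfy $\mathfrak m_s\mathcal O_Y=\mathcal O_Y(-E)$. Let $L$ be an ample $\mathbb Q$-divisor on $Y$, and $k\geq1$ an integer. Then there is a pointed finite étale cover $(S',s')\to(S,s)$ such that $L-kE'$ is ample on $Y'=Y\times_SS'$. Here $E'$ is the copy of $E$ over $s'$.*

*Proof.* Replacing $k$ by $k+1$, it suffices to make $L-kE'$ nef. We show, by induction on the dimension of a closed subset $Z\subseteq Y$, that on some cover $L-kE'$ is non-negative on all curves lying over $Z$.

Curves contracted by $h$ always satisfy this, because $\mathcal O(-E')$ is relatively generated. The other curves meet every copy of $E$ non-negatively, so the property persists on further covers. We may therefore assume that $Z$ is irreducible of dimension $d$ and is not contracted.

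Since $S$ is large, there are Galois covers on which every component $Z'$ over $Z$ has arbitrarily large degree $e$ over $Z$. For $m$ large and divisible,
$$h^0(Z',mL)\sim e\,(L^d\cdot Z)\,\frac{m^d}{d!},\qquad \sum_{0\leq j<mk}h^0(Z'\cap E',mL-jE')\leq Cm^d.$$
The constant $C$ does not depend on the cover, since near $E'$ the variety $Z'$ is a union of some of the finitely many branches of $Z$ along $E$. So for $e$ large, $m(L-kE')$ has a non-zero section on each $Z'$. Negative curves lie in the zero loci of these sections, and we apply induction to their union. ∎

**Proposition 3.2.** *Let $f\colon X\to S$ be surjective with $S$ reduced and large. Let $\pi\colon S\to T$ be generically finite with $T$ projective. Then $\mathfrak p(f)=\mathfrak p(\pi f)$.*

*Proof.* By (2.1) it is enough to prove $\mathfrak b(f)\subseteq\mathfrak p(\pi f)$ along a given fibre $f^{-1}(s)$, and then to apply this to the covers of $X$.

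The space $S$ is Moishezon. Choose a projective resolution $h\colon Y\to S$ with $\mathfrak m_s\mathcal O_Y=\mathcal O_Y(-E)$, and a smooth birational model $X^+\to X$ on which $f$ lifts to $f^+\colon X^+\to Y$. Put $\mathcal F=f^+_*\omega_{X^+}$, so that $h_*\mathcal F=f_*\omega_X$. By the theorem on formal functions,
$$h_*\mathcal F(-kE)\subseteq\mathfrak m_s\,h_*\mathcal F\quad\text{for some }k.$$

Let $H$ be an ample divisor on $T$. Its pullback to $Y$ is nef and big. So it is $\mathbb Q$-linearly equivalent to $L+\Delta$, with $L$ ample, $\Delta\geq0$ and $(X^+,f^{+*}\Delta)$ klt. Take the cover given by Lemma 3.1. By §2.4(a), $H^1(Y',\mathcal F(H-kE'))=0$. The Leray spectral sequence then gives $H^1(S',h_*\mathcal F(H-kE'))=0$.

Hence the pullback of $f_*\omega_X\otimes\pi^*\mathcal O(H)$ to $S'$ is generated at $s'$ by global sections. Since $H$ is locally trivial on $T$, the required inclusion follows. ∎

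### 3.2. The induction

Let $\rho$ be any linear representation of $\pi_1(X)$. Passing to a finite étale cover, we assume that its image is neat. Call a morphism $g\colon X'\to B$ *good* if:

- $X'$ is a connected finite étale cover of $X$;
- $B$ is normal, projective and large, and $g$ is surjective with connected fibres;
- $\mathfrak p(g)=\mathfrak p_{X'}$;
- $\rho(\pi_1F)$ is solvable for a general fibre $F$.

**Lemma 3.3.** *A good morphism exists.*

*Proof.* The Zariski closure of $\mathrm{Im}\,\rho$ maps onto a product of simple adjoint groups $G_i$, with solvable kernel. Let $\rho'=\bigoplus\rho_{G_i}$, as in §2.2. Its Zariski closure is a subdirect product of simple groups, hence semisimple. The cover $X_{\rho'}$ is closed in the product of the covers of Theorem 2.1, so it is holomorphically convex. Let $\widetilde B$ be its Remmert reduction.

Take a torsion-free subgroup $\Gamma'\subseteq\mathrm{Im}\,\rho'$ of finite index. It acts freely on $\widetilde B$, and we get
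$$g\colon X'=X_{\rho'}/\Gamma'\longrightarrow B=\widetilde B/\Gamma'.$$
The space $B$ is finite over a product of projective varieties, so it is projective. Since $\widetilde B$ is Stein, $\rho'$ defines a large local system on $B$. On the fibres of $g$, the representation $\rho'$ is trivial, so $\rho$ is solvable.

Let $\nu\colon X''\to X'$ be finite étale. The cover $X''_{\rho'}$ is proper over $\widetilde B$. By Cartan's Theorem A, its holomorphic $n$-forms generate the pullback of $\mathfrak b(g\nu)\,\omega_{X''}$. By Theorem 1.6, they are limits of sections of the pullback of $\mathfrak p_{X''}\omega_{X''}$. Sections of a coherent subsheaf form a closed subspace, so $\mathfrak b(g\nu)\subseteq\mathfrak p_{X''}$. Thus $\mathfrak p(g)=\mathfrak p_{X'}$. ∎

**Lemma 3.4.** *If $g\colon X'\to B$ is good and $\dim B$ is maximal, then $\rho(\pi_1F)$ is trivial.*

*Proof.* Suppose that $H=\rho(\pi_1F)$ is non-trivial. Its Zariski closure is connected and solvable, so $H^{\mathrm{ab}}\otimes\mathbb Q\neq0$.

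Let $g\colon X^\circ\to B^\circ$ be the restriction to a smooth dense open set over which $g$ is smooth. The group $\pi_1(X^\circ)$ acts on $H_1(F,\mathbb Q)$ by conjugation. On the quotient $H^{\mathrm{ab}}\otimes\mathbb Q$ this action factors through $\pi_1(X')$.

By Deligne's theorem, the local system $(R^1g_*\mathbb Q)^\vee$ on $B^\circ$ is semisimple, and its isotypic components are subvariations of Hodge structure. Let $\mathbb V$ be the sum of those components whose pullback to $X^\circ$ extends to a local system on $X'$. We have just seen that $\mathbb V\neq0$. Give it the lattice obtained by projecting $H_1(F,\mathbb Z)$. By Griffiths' extension theorem, its pullback extends to a polarizable integral variation on $X'$, still denoted $\mathbb V$. This defines an abelian scheme $\mathcal A_{X'}\to X'$.

The projection $H_1(F,\mathbb Q)\to\mathbb V|_F$ is a monodromy-invariant Hodge class in $H^1(F,\mathbb V)$. By the global invariant cycle theorem [Sa], it lies in the image of $H^1(X',\mathbb V)$. The latter is a polarizable Hodge structure of weight $0$ [Zu]. Hence a non-zero multiple of the projection lifts to an integral Hodge class $c$. Consider the exponential sequence
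$$0\to\mathbb V_{\mathbb Z}\to(\mathbb V\otimes\mathcal O_{X'})/F^0\to\mathcal A_{X'}\to0.$$
Since $c$ lies in $F^0$, it vanishes in $H^1$ of the middle term. So $c$ is the class of a section $\sigma$ of $\mathcal A_{X'}$. On $F$ the abelian scheme is constant, while $\sigma$ is not, because $c|_F\neq0$.

After a finite étale cover of $X'$, a level structure gives a map $\mu$ to a fine moduli space of polarized abelian varieties. Its image carries a large local system. Let $g_1\colon X'\to B_1$ be the Stein factorization of $(g,\mu)$. Then $B_1$ is large and generically finite over $B$. By Proposition 3.2, $\mathfrak p(g_1)=\mathfrak p(g)$.

The scheme $\mathcal A_{X'}$ comes from an abelian scheme $\mathcal A\to B_1$, and $\sigma$ is a morphism $a\colon X'\to\mathcal A$ over $B_1$. Theorem 1.8, applied to the finite étale covers of $X'$, gives $\mathfrak p(a)=\mathfrak p(g_1)$. So the Stein factorization of $a$ is good. Its target has dimension greater than $\dim B$, a contradiction. ∎

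To prove Theorem 1.3, let $\rho$ be the pullback of the large local system, and take $g$ as in Lemma 3.4. Then $f$ contracts the general fibres of $g$. So the image of $(f,g)\colon X'\to S\times B$ is large and generically finite over $B$. By (2.1) and Proposition 3.2, on $X'$ we have
$$\mathfrak p_{X'}\subseteq\mathfrak p(f)\subseteq\mathfrak p\big((f,g)\big)=\mathfrak p(g)=\mathfrak p_{X'}.$$
The equality $\mathfrak p_{X'}=\mathfrak p(f)$ descends to $X$. ∎

**Remark 3.5.** The proof uses less than the stated hypothesis. It is enough that $S$ be large, and that $f$ contract the curves through a very general point on which some fixed linear representation has finite image. In particular, if $X$ has large algebraic fundamental group and a generically large linear representation, then some finite étale cover has globally generated canonical bundle.

## 4. Examples

### 4.1. Linear fundamental groups

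We prove Corollary 1.4. By (2.1) we may assume that $\pi_1(X)$ is torsion-free. The universal cover is holomorphically convex [EKPR], and $\pi_1(X)$ acts freely on its Remmert reduction. The quotient $S$ is the target of $\mathrm{sh}_X$, and it carries a large local system.

Every finite étale cover of $X$ comes from $S$. So Theorem 1.3 gives $\mathfrak p_X=\mathfrak p(\mathrm{sh}_X)=\mathfrak b(\mathrm{sh}_X)$. By Cartan's Theorem A, this ideal pulls back to the canonical base ideal of the universal cover. ∎

### 4.2. Non-vanishing and very ampleness

We prove Corollary 1.7. In case (i), the morphism $g$ of Lemma 3.4 is birational, so $\mathfrak p_{X'}=\mathfrak p(g)\neq0$.

In case (ii), $\rho$ is trivial on all fibres of the morphism constructed in Lemma 3.3. So these fibres are points, and $\widetilde X=X_{\rho'}$ is Stein. Take a tower $X_j$ as in Theorem 2.2. By Theorem 1.6, $K(x,x)>0$ for all $x$. Hence $K_j(x,x)\geq c>0$ for all $x$ and all large $j$.

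Also by Theorem 1.6, each subscheme of length two of $\widetilde X$ is separated by forms coming from some $X_j$. This is an open condition. So for each $R$, all such subschemes of diameter $\leq R$ are separated once $j$ is large.

If no $\omega_{X_j}$ is very ample, there are therefore unseparated points $x_j,y_j\in X_j$ with $d(x_j,y_j)\to\infty$. After translating and passing to a subsequence, lifts of the $x_j$ converge to a point $x$. The unit-norm multiples $s_j$ of $K_j(\cdot,x_j)$ converge to the unit-norm multiple of $K(\cdot,x)$. Thus no mass escapes, and the mean value inequality gives $|s_j(y_j)|\to0$. But $s_j$ is also proportional to $K_j(\cdot,y_j)$, so $|s_j(y_j)|^2=K_j(y_j,y_j)\geq c$. This is a contradiction. ∎

**Remark 4.1.** Abelian varieties show that semisimplicity is needed in Theorem 1.6 and in Corollary 1.7(ii). The cover is needed in Corollary 1.5. Indeed, a fake projective plane has a large local system, but $\mathrm{PBs}|\omega_X|=X$ and $\mathcal O_X$ is exceptional.

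## 5. Square-integrable forms: proof of Theorem 1.6

Put $\widetilde X=X_\rho$ and $\Gamma=\mathrm{Im}\,\rho$, and fix $x_0\in\widetilde X$. Replacing $X$ by a finite intermediate cover, we assume that $\Gamma$ is neat. Then $\Gamma$ embeds in a product of simple adjoint groups $G_i$, by Zariski dense representations $\sigma_i$. Let $R_i\subseteq\mathrm{Hom}(\Gamma,G_i)$ be the smallest closed subvariety defined over $\overline{\mathbb Q}$ that contains $\sigma_i$.

For each $i$ and each Zariski dense $\tau\in R_i(\overline{\mathbb Q})$, choose a number field of definition. For each of its places, §2.3 gives a harmonic map $u$ for $\mathrm{Ad}\,\tau$. Let $\mathcal U$ be the countable family of these maps. Each $\mathrm{Ad}\,\tau$ is absolutely irreducible on every subgroup of finite index.

### 5.1. An exhaustion function

Set
$$\psi(x)=\sup_{u\in\mathcal U}\frac{d(u(x),u(x_0))}{1+\mathrm{Lip}(u)}.$$
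This function is non-negative, $1$-Lipschitz and psh.

**Lemma 5.1.** *The function $\psi$ is proper.*

*Proof.* Consider the regular functions $t_\gamma(\tau)=\mathrm{tr}\,\mathrm{Ad}\,\tau(\gamma)$ on $\bigsqcup R_i$. By Burnside's theorem, there is a finite set $D\subseteq\Gamma$ whose image under each $\mathrm{Ad}\,\sigma_i$ spans the matrix algebra. Then the functions $t_{\gamma\delta}$, for $\delta\in D$, determine $\gamma$.

Suppose that $\psi(\gamma x_0)\leq c$. Then $\psi(\gamma\delta x_0)\leq c'$, with $c'$ independent of $\gamma$. If $u$ is the map attached to $\tau$ and to a place $v$, it follows that
$$|t_{\gamma\delta}(\tau)|_v\leq N\exp\big(c'(1+\mathrm{Lip}(u))\big).\tag{5.1}$$

The points $\tau$ under consideration are dense in $R_i(\mathbb C)$. So (2.2) and (5.1) bound $|t_{\gamma\delta}|$ on $R_i(\mathbb C)$ by a fixed polynomial in $\|\tau\|$. Regular functions with this growth span a finite-dimensional space. Hence they are determined by their values at finitely many of our points $\tau$.

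For each of these $\tau$, the values $t_{\gamma\delta}(\tau)$ lie in a fixed number field and are integral outside a fixed finite set of places. At the remaining places they are bounded, by (5.1). So there are finitely many possible values, and finitely many $\gamma$. Since $X$ is compact and $\psi$ is Lipschitz, $\psi$ is proper. ∎

### 5.2. A compact family of weights

For $u\in\mathcal U$, let $\Phi_u$ be the following set of psh functions, each normalized to vanish at $x_0$:

- in the non-archimedean case, the functions $\log|v|_x$ with $v\neq0$;
- in the complex case, the functions $\sum_j\log|e_1\wedge\dots\wedge e_j|_x$ with $(e_j)$ a basis.

They have a common Lipschitz constant $L_u$. They are parametrized continuously by a compact space, namely a projective space or a flag manifold.

Choose $\varepsilon_u>0$ with $\sum\varepsilon_uL_u\leq1$, and let $\Phi$ be the set of sums $\sum\varepsilon_u\varphi_u$ with $\varphi_u\in\Phi_u$. Then $\Phi$ is compact for locally uniform convergence. Up to additive constants, it is stable under $\Gamma$.

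**Lemma 5.2.** *Let $\varphi\in\Phi$, and let $\eta\neq0$ be a holomorphic $(n-1)$-form on $\widetilde X$ with $i\partial\bar\partial\varphi\wedge\eta\wedge\bar\eta=0$. Then $\partial\psi\wedge\eta=0$ almost everywhere.*

*Proof.* Locally $\eta$ is the contraction of a holomorphic volume form with a holomorphic vector field $\xi$. It suffices to show that every $u\in\mathcal U$ is constant along the integral curves of $\xi$. By positivity, the hypothesis holds for each summand $\varphi_u$.

*The complex case.* This is a variant of an argument of Mok [Mo]. Put $A=\theta(\xi)$. A flat section $v$ satisfies $\nabla_\xi v=-Av$ and $\nabla_{\bar\xi}v=-A^*v$. Hence $\xi|v|^2=-2\langle Av,v\rangle$ and $\bar\xi\xi|v|^2=2|Av|^2+2|A^*v|^2$, so that
$$\bar\xi\xi\log|v|=\frac{|Av\wedge v|^2+|A^*v\wedge v|^2}{|v|^4}.$$
Apply this in the exterior powers to $v=e_1\wedge\dots\wedge e_j$. We find that $A$ and $A^*$ preserve the same complete flag. So $A$ is normal.

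On a suitable small ball, an eigenprojection $P$ of $A$ is holomorphic and self-adjoint, so $\nabla P=0$. It commutes with $\theta$, hence with $\theta^*$. Thus $P$ is flat, that is, a constant matrix.

Let $\mathfrak A_x$ be the commutative unital algebra generated by $\theta(T_x)$. These algebras form a real analytic bundle over the preimage of a dense Zariski open subset of $X$. By analytic continuation, $P\in\mathfrak A_x$ at every point of this preimage. The constant idempotents with this property form a finite set, stable under conjugation by $\Gamma$. So $P$ commutes with a subgroup of finite index, and $P=1$.

Therefore $A$ is scalar and traceless on the ball, hence zero. By analytic continuation $\theta\wedge\eta=0$ everywhere, as required.

*The non-archimedean case.* Write $f_v=\log|v|$, with $v$ the vector defining $\varphi_u$. The Cauchy–Schwarz inequality for positive currents gives $\partial\bar\partial f_v\wedge\eta=0$. So the $n$-form $\partial f_v\wedge\eta$ is holomorphic.

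Pull back to a connected component $\widetilde Y$ of $Y\times_X\widetilde X$. Its group $\Gamma'$ has finite index in $\Gamma$. By (2.3), at almost every point $\partial f_v$ is one of the $\alpha_j$. So, after renumbering, $\partial f_v\wedge\eta=\alpha_1\wedge\eta$ on a set of positive measure, and hence everywhere. Put
$$I=\{j:\alpha_j\wedge\eta=\alpha_1\wedge\eta\}.$$
Then $\partial f_v\in\{\alpha_j\}_{j\in I}$ almost everywhere. The $\alpha_j$ are $\Gamma'$-invariant, so the same holds for $f_w$, for every $w\in\Gamma'v$.

Among the forms $\alpha_j-\alpha_1$ with $j\in I$, choose a maximal generically independent set $\vartheta_1,\dots,\vartheta_r$. On the open set $Y^\circ$ where they are independent, they define a foliation to which $\xi$ is tangent. In particular $r<n$. The differences $f_w-f_{w'}$ are constant along its leaves in $\widetilde Y$. So if $x$ and $y$ lie on one leaf, the ratio $c=|w|_y/|w|_x$ does not depend on $w\in\Gamma'v$.

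By irreducibility $\Gamma'v$ contains a basis. By cocompactness there is then a constant $C$ with the following property: for every $x$, the orbit contains a basis $(w_j)$ with $\max_j|c_jw_j|_x\leq C\,|\sum c_jw_j|_x$ for all scalars $c_j$. Therefore
$$|\cdot|_y\leq Cc\,|\cdot|_x,\qquad|\cdot|_x\leq Cc^{-1}|\cdot|_y.$$
The two norms have the same determinant. So $d(u(x),u(y))$ is bounded independently of $x$, $y$ and the leaf.

Let $b(x)$ be the supremum of $d(u(x),u(y))^2$ over the points $y$ of the leaf through $x$. This bounded, lower semicontinuous function descends to $Y^\circ$. Along each leaf it is uniformly Lipschitz, and it satisfies $i\partial\bar\partial b\geq\beta$ by (2.4).

Put $\Omega=\bigwedge_j i\vartheta_j\wedge\bar\vartheta_j$, and let $\kappa_Y$ be a Kähler form on $Y$. Integrate by parts along the leaves. For every test function $\chi\geq0$ on $Y^\circ$ we obtain
$$\int_Y\chi\,\beta\wedge\Omega\wedge\kappa_Y^{n-r-1}\leq C'\int_Y|d\chi|\,\kappa_Y^n.$$
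Since $Y\setminus Y^\circ$ is a proper analytic subset, we can let $\chi\to1$ with the right side tending to $0$. So $\beta$ vanishes along the leaves, and $\alpha_j\wedge\eta=0$ for all $j$. Thus the Lipschitz map $u$ has zero derivative along the integral curves of $\xi$ almost everywhere, and it is constant along them. ∎

### 5.3. The basic estimate

For a function $w$ on $\widetilde X$, let $\|\cdot\|_w$ be the $L^2$ norm with weight $e^{-w}$.

**Proposition 5.3.** *For every $\Lambda>0$ there are $\delta,C>0$ with the following property. Let $w$ be $\Lambda$-Lipschitz with $i\partial\bar\partial w\geq-\delta\kappa$, and let $s$ be a compactly supported Lipschitz $(n,0)$-form. Then there is a holomorphic $n$-form $h$ with $\|s-h\|_w\leq C\|\bar\partial s\|_w$.*

The integration by parts against $\varphi$ below is Gromov's device [Gr], also used in [JZ, DW]. The last step is modelled on [Ta].

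*Proof.* Richberg's regularization in a $\Gamma$-invariant atlas changes $w$ by at most $1$, and changes $\Lambda+1$ and $\delta$ by bounded factors. So we may assume that $w$ is smooth. By Hilbert space duality, it suffices to prove
$$\|\alpha\|_w\leq C\|\bar\partial^*\alpha\|_w$$
for all $(n,1)$-forms $\alpha\in\mathrm{Dom}\,\bar\partial^*\cap\overline{\mathrm{Im}\,\bar\partial}$.

Suppose that no $\delta$ and $C$ work. Then there are smooth $\Lambda$-Lipschitz weights $w_k$ with $i\partial\bar\partial w_k\geq-\kappa/k$, and such forms $\alpha_k$ of norm $1$ with $\|\bar\partial^*\alpha_k\|_{w_k}\to0$. The metric is complete. So we can approximate $\alpha_k$, in the graph norm of $\bar\partial$ and $\bar\partial^*$, by $\eta_k\wedge\kappa$, where $\eta_k$ is a smooth compactly supported $(n-1,0)$-form.

Write $\partial_w\eta=e^w\partial(e^{-w}\eta)$ and $T_\eta=i^{(n-1)^2}\eta\wedge\bar\eta$. For $\alpha=\eta\wedge\kappa$ we have $|\bar\partial^*\alpha|=|\partial_w\eta|$, and the Bochner–Kodaira identity [Be] reads
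$$\|\bar\partial\eta\|_w^2+\int i\partial\bar\partial w\wedge T_\eta\,e^{-w}=\|\bar\partial\alpha\|_w^2+\|\bar\partial^*\alpha\|_w^2.$$
Hence $\|\bar\partial\eta_k\|_{w_k}\to0$. Fix $\varphi\in\Phi$. Since $\varphi$ is $1$-Lipschitz, integration by parts gives
$$\int i\partial\bar\partial\varphi\wedge T_\eta\,e^{-w}\leq C_0\|\eta\|_w\big(\|\partial_w\eta\|_w+\|\bar\partial\eta\|_w\big).$$

Consider the positive measures $\mu_k=|\eta_k|^2e^{-w_k}dV$ and
$$\nu_k=\big(|\bar\partial\eta_k|^2+|\partial_{w_k}\eta_k|^2+|\alpha_k-\eta_k\wedge\kappa|^2\big)e^{-w_k}dV+i\partial\bar\partial\varphi\wedge T_{\eta_k}e^{-w_k}.$$
We may assume that $\mu_k$ has mass $1$, and that $\nu_k$ has mass at most $\epsilon_k$, where $0<\epsilon_k\to0$.

Take an exhaustion $B_1\subset B_2\subset\cdots$ of $\widetilde X$ by balls, with $\Gamma B_1=\widetilde X$. Let $m_j$ bound the multiplicity of the covering by the translates of $B_j$. Then
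$$\sum_\gamma\sum_j\frac{(\mu_k+\nu_k/\epsilon_k)(\gamma B_j)}{2^jm_j}\leq2\leq2\sum_\gamma\mu_k(\gamma B_1).$$
So there is a $\gamma_k$ with $\mu_k(\gamma_kB_1)>0$ such that, for all $j$,
$$(\mu_k+\nu_k/\epsilon_k)(\gamma_kB_j)\leq2^{j+1}m_j\,\mu_k(\gamma_kB_1).$$

Translate all the data by $\gamma_k$, so that $\varphi$ becomes some $\varphi_k\in\Phi$. Normalize so that $w_k(x_0)=0$ and $\mu_k(B_1)=1$. Now $\mu_k$ is bounded and $\nu_k\to0$ on every compact set.

Along a subsequence, $w_k\to w$ and $\varphi_k\to\varphi_\infty\in\Phi$ locally uniformly. By the elliptic estimate for $\bar\partial$ and Rellich's lemma, we may also assume that $\eta_k$ converges in $W^{1,2}_{\mathrm{loc}}$ to a holomorphic form $\eta\neq0$. Then
$$\partial(e^{-w}\eta)=0,\qquad\alpha_k\to\eta\wedge\kappa\ \text{ in }L^2_{\mathrm{loc}},\qquad i\partial\bar\partial\varphi_\infty\wedge T_\eta=0.$$
For the last equality, multiply by a test function $\chi$ and integrate by parts once. The forms $\bar\partial\varphi_k$ converge weakly-$*$ in $L^\infty$, and the forms $\partial(\chi T_{\eta_k})$ converge in $L^1$.

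By Lemma 5.2, $\partial\psi\wedge\eta=0$. Let $\chi\geq0$ now be a test function on $\mathbb R$. The Lipschitz form $\zeta=\chi(\psi)e^{-w}\bar\eta$ is $\bar\partial$-closed, and by Lemma 5.1 it has compact support. Since $\alpha_k\in\overline{\mathrm{Im}\,\bar\partial}$, we have $\int\alpha_k\wedge\zeta=0$. In the limit,
$$\int\chi(\psi)\,|\eta|^2e^{-w}dV=0$$
for every $\chi$. This contradicts $\eta\neq0$. ∎

### 5.4. Approximation

Let $s$ be a holomorphic $n$-form on $\widetilde X$. Fix a smooth function $\chi$ on $\mathbb R$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $s_R=\chi(\psi-R)\,s$.

*Step 1: reduction to exponential growth.* Fix $R$. Let $\lambda$ be a smooth convex function that vanishes on $(-\infty,R-1]$, satisfies $\lambda''\geq1$ on $[R,R+1]$, and is affine near $+\infty$. For $t>0$ and $w=t\lambda(\psi)$ we have
$$i\partial\bar\partial w\geq t\lambda''(\psi)\,i\partial\psi\wedge\bar\partial\psi.$$
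Demailly's estimate for psh weights on complete Kähler manifolds [De, Théorème 5.1] gives a solution of $\bar\partial v_t=\bar\partial s_R$ with
$$\|v_t\|_w^2\leq\frac1t\int|\chi'(\psi-R)|^2|s|^2dV.$$
As $t\to\infty$, the holomorphic forms $s_R-v_t$ converge to $s$ on $\{\psi<R-1\}$. Each of them has finite norm $\|\cdot\|_{\Lambda\psi}$ for some $\Lambda$. Since $R$ is arbitrary, we may assume that $\|s\|_{\Lambda\psi}<\infty$.

*Step 2: square-integrable forms.* Take $\delta$ and $C$ from Proposition 5.3. Choose a smooth function $\lambda_R$ that is eventually constant and satisfies
$$\lambda_R(r)=\Lambda r\ \text{ for }r\leq R+1,\qquad0\leq\lambda_R'\leq\Lambda,\qquad\lambda_R''\geq-\delta.$$
The weight $w_R=\lambda_R(\psi)$ satisfies the hypotheses of the proposition. So there are holomorphic forms $h_R$ with
$$\|s_R-h_R\|_{w_R}^2\leq C^2\|\bar\partial s_R\|^2_{\Lambda\psi}\leq C'\int_{\psi\geq R}|s|^2e^{-\Lambda\psi}dV\longrightarrow0.$$
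Hence $h_R\to s$ locally uniformly. Since $w_R$ is bounded, $h_R$ is square-integrable.

*Step 3: finite covers.* The group $\Gamma$ is residually finite, so Theorem 2.2 applies. The forms $K(\cdot,y)$ span a dense subspace of the $L^2$ holomorphic forms. They are limits of the forms $K_j(\cdot,y)$, which come from finite covers. This proves Theorem 1.6. ∎

## 6. Abelian schemes: proof of Theorem 1.8

We adapt the arguments of [PP] and [PPS], using induction on the relative dimension of $\mathcal A$. Relative dimension $0$ is trivial. We allow $X$ to be disconnected, provided that each component dominates $B$. If the statement holds for $m$, it holds for all multiples of $m$. It can also be checked after a finite étale base change.

Put $\mathcal F=a_*\omega_X$, and let $\mathcal G$ be a direct summand. For $y\in B$, let $\mathcal G_y$ be the derived restriction of $\mathcal G$ to the fibre $A_y$. Consider the Zariski closed sets
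$$W^k_y(\mathcal G)=\{P\in\mathrm{Pic}^0A_y : H^j(A_y,\mathcal G_y\otimes P)\neq0\text{ for some }j\geq k\}.$$

View $P$ as a unitary character, and extend it over a contractible neighbourhood of $y$. By base change and Nakayama's lemma, $P\in W^k_y(\mathcal G)$ if and only if $R^jp_*(\mathcal G\otimes P)$ has non-zero stalk at $y$ for some $j\geq k$. These sheaves are torsion-free by §2.4(b),(c). So *as sets of characters, the $W^k_y(\mathcal G)$ are locally constant in $y$*.

Applying §2.4(d) to a general fibre, we see that every $W^k_y(\mathcal F)$ is a finite union of torsion translates of abelian subvarieties of codimension $\geq k$. Pulling $X$ back by $[m]$ replaces these sets by their images under multiplication by $m$. So we may assume that their components are abelian subvarieties. After a finite étale base change, each component is monodromy invariant. It is then of the form $q^*\mathrm{Pic}^0A'_y$, for a quotient $q\colon\mathcal A\to\mathcal A'$ of abelian schemes with connected fibres.

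By Saito's theory [Sa], $\mathcal F$ is a direct sum of sheaves $\mathcal G$, each of which is the lowest Hodge piece of a simple polarizable Hodge module $M$. We treat these summands one at a time.

*Case 1: for some $k\geq1$, the set $W^k_y(\mathcal G)$ has a component of codimension $k$.* This is also a component of $W^k_y(\mathcal F)$. So it comes from a quotient $q$ of relative dimension $k$. For general $y$ and general $P\in\mathrm{Pic}^0A'_y$, §2.4(b),(d) give
$$H^j(A_y,\mathcal G_y\otimes q^*P)=H^0(A'_y,R^jq_*\mathcal G_y\otimes P).$$
Hence $R^kq_*\mathcal G\neq0$. By strictness of direct images, the perverse direct image $\mathcal H^kq_*M$ is non-zero. Its shifted pullback is a quotient of $M$ [BBD, 4.2.6]. As $M$ is simple, $M$ is pulled back from $\mathcal A'$.

The relative canonical bundle of $q$ comes from $B$, so it follows that $\mathcal G=q^*q_*\mathcal G$. Now $q_*\mathcal G$ is a summand of $(qa)_*\omega_X$, and we conclude by induction.

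*Case 2: for all $k\geq1$, every component of $W^k_y(\mathcal G)$ has codimension $>k$.* Let $z\in A_y$, and let $\ell\colon\mathcal G\to\mathbb C(z)$ be a non-zero morphism. By adjunction it gives a non-zero morphism $\mathcal G_y\to\mathbb C(z)$. The Fourier–Mukai equivalence turns this into a non-zero morphism $\mathcal K\to\mathcal L$. Here $\mathcal L$ is a line bundle on $\mathrm{Pic}^0A_y$, and $\mathcal H^k(\mathcal K)$ is supported on $W_y^k(\mathcal G)$.

The codimension hypothesis gives $\mathrm{Ext}^k(\mathcal H^k(\mathcal K),\mathcal L)=0$ for $k\geq1$. So $\mathcal H^0(\mathcal K)\to\mathcal L$ is non-zero. It is therefore surjective at some torsion point $P\notin W^1_y(\mathcal G)$. The fibre of $\mathcal H^0(\mathcal K)$ at $P$ is
$$H^0(A_y,\mathcal G_y\otimes P)=p_*(\mathcal G\otimes P)\otimes\mathbb C(y).$$
Thus $\ell$ is non-zero on some section of $\mathcal G\otimes P$ defined near $A_y$.

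The image of $p^*p_*[m]^*\mathcal G\to[m]^*\mathcal G$ descends along $[m]$ to a subsheaf $\mathcal G^{(m)}\subseteq\mathcal G$. These subsheaves grow with the divisibility of $m$, so there is a largest one. If $P$ has order dividing $m$, then $[m]^*P$ is trivial. Hence no non-zero $\ell$ vanishes on the largest $\mathcal G^{(m)}$. By Nakayama's lemma it equals $\mathcal G$. ∎

## References

[AB] N. A'Campo, M. Burger, *Réseaux arithmétiques et commensurateur d'après G. A. Margulis*, Invent. Math. 116 (1994).

[BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[Be] B. Berndtsson, *An introduction to things $\bar\partial$*, IAS/Park City Math. Ser. 17 (2010).

[Ca] F. Caucci, *Paracanonical base locus, Albanese morphism, and semi-orthogonal indecomposability of derived categories*, arXiv:2110.06795.

[CCE] F. Campana, B. Claudon, P. Eyssidieux, *Représentations linéaires des groupes kählériens: factorisations et conjecture de Shafarevich linéaire*, Compos. Math. 151 (2015).

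[CJ] J. A. Chen, Z. Jiang, *Positivity in varieties of maximal Albanese dimension*, J. Reine Angew. Math. 736 (2018).

[Co] K. Corlette, *Flat $G$-bundles with canonical metrics*, J. Differential Geom. 28 (1988).

[DD] G. Di Cerbo, L. F. Di Cerbo, *On Seshadri constants of varieties with large fundamental group*, arXiv:1411.1033.

[De] J.-P. Demailly, *Estimations $L^2$ pour l'opérateur $\bar\partial$ d'un fibré vectoriel holomorphe semi-positif au-dessus d'une variété kählérienne complète*, Ann. Sci. ENS 15 (1982).

[DW] Y. Deng, B. Wang, *$L^2$-vanishing theorem and a conjecture of Kollár*, arXiv:2409.11399.

[EKPR] P. Eyssidieux, L. Katzarkov, T. Pantev, M. Ramachandran, *Linear Shafarevich conjecture*, Ann. of Math. 176 (2012).

[Ey] P. Eyssidieux, *Sur la convexité holomorphe des revêtements linéaires réductifs d'une variété projective algébrique complexe*, Invent. Math. 156 (2004).

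[Gr] M. Gromov, *Kähler hyperbolicity and $L_2$-Hodge theory*, J. Differential Geom. 33 (1991).

[GS] M. Gromov, R. Schoen, *Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one*, Publ. Math. IHÉS 76 (1992).

[JZ] J. Jost, K. Zuo, *Vanishing theorems for $L^2$-cohomology on infinite coverings of compact Kähler manifolds and applications in algebraic geometry*, Comm. Anal. Geom. 8 (2000).

[KO] K. Kawatani, S. Okawa, *Nonexistence of semiorthogonal decompositions and sections of the canonical bundle*, arXiv:1508.00682.

[Ko1] J. Kollár, *Higher direct images of dualizing sheaves II*, Ann. of Math. 124 (1986).

[Ko2] J. Kollár, *Shafarevich maps and automorphic forms*, Princeton, 1995.

[Li] X. Lin, *On nonexistence of semi-orthogonal decompositions in algebraic geometry*, arXiv preprint, 2021.

[LPS] L. Lombardi, M. Popa, C. Schnell, *Pushforwards of pluricanonical bundles under morphisms to abelian varieties*, arXiv:1705.01975.

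[Mo] N. Mok, *Factorization of semisimple discrete representations of Kähler groups*, Invent. Math. 110 (1992).

[Ok] S. Okawa, *Semiorthogonal indecomposability of minimal irregular surfaces*, arXiv:2304.14048.

[Pi] D. Pirozhkov, *Admissible subcategories supported on curves*, arXiv:2506.16567.

[PP] G. Pareschi, M. Popa, *Regularity on abelian varieties I*, J. Amer. Math. Soc. 16 (2003).

[PPS] G. Pareschi, M. Popa, C. Schnell, *Hodge modules on complex tori and generic vanishing for compact Kähler manifolds*, Geom. Topol. 21 (2017).

[Ra] M. S. Raghunathan, *Discrete subgroups of Lie groups*, Springer, 1972.

[Sa] M. Saito, *Modules de Hodge polarisables*, Publ. RIMS 24 (1988); *On Kollár's conjecture*, Proc. Sympos. Pure Math. 52 (1991).

[Si] C. Simpson, *Higgs bundles and local systems*, Publ. Math. IHÉS 75 (1992).

[Ta] K. Takegoshi, *Higher direct images of canonical sheaves tensorized with semi-positive vector bundles by proper Kähler morphisms*, Math. Ann. 303 (1995).

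[Ye] S.-K. Yeung, *Very ampleness of line bundles and canonical embedding of coverings of manifolds*, Compositio Math. 123 (2000).

[YY] S. Yoo, J. Yum, *Limit of Bergman kernels on a tower of coverings of compact Kähler manifolds*, arXiv:2202.01638.

[Zu] S. Zucker, *Hodge theory with degenerating coefficients*, Ann. of Math. 109 (1979).
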